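# Time quasi-periodic standing gravity water waves in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct small amplitude, time quasi-periodic standing waves for the three-dimensional pure gravity water waves equations in a rectangular tank. For a flat bottom of any depth and most side lengths, the superposition of the two fundamental sloshing modes continues to a solution with two independent frequencies. If small corrugations of the bottom are used as parameters, the number of frequencies is arbitrary. The proof uses neither conservation of momentum nor second order Melnikov conditions. Since the dispersion relation is sublinear, the linearized equation can be made time independent, though not diagonal, up to a smoothing remainder. The resulting operator is inverted by a multiscale argument.

## 1. Introduction and main result

We study an ideal irrotational fluid under gravity, in a tank with cross section $\prod_{i=1}^d[0,\pi/\kappa_i]$. The three-dimensional fluid corresponds to $d=2$, and the proofs are the same for every $d$. We rescale the horizontal variables to $[0,\pi]^d$ and reflect across the walls. All functions are then defined on $\mathbb T^d$ and are even in each $x_i$. We write $\nabla_\kappa=(\kappa_i\partial_{x_i})_i$ and $|\xi|_\kappa^2=\sum\kappa_i^2\xi_i^2$.

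The fluid fills the region $-\beta(x)<y<\eta(t,x)$, where $\beta\in C^\infty(\mathbb T^d)$ is positive and $\int\eta\,dx=0$. With unit gravity, the equations in the form of Zakharov and Craig–Sulem (see [16]) are

$$
\partial_t\eta=G(\eta)\psi,\qquad
\partial_t\psi=-\eta-\frac{|\nabla_\kappa\psi|^2}{2}+\frac{(G(\eta)\psi+\nabla_\kappa\eta\cdot\nabla_\kappa\psi)^2}{2(1+|\nabla_\kappa\eta|^2)}-c. \tag{1.1}
$$

Here $c$ is the Bernoulli constant and $G(\eta)\psi=(\Phi_y-\nabla_\kappa\eta\cdot\nabla_\kappa\Phi)|_{y=\eta}$. The potential $\Phi$ is harmonic, equals $\psi$ on the free surface, and has no flux through the bottom.

Let $e_1,\dots,e_\nu$, $\nu\ge2$, be eigenfunctions of $G(0)$ with positive eigenvalues $(\omega_i^*)^2$. For $a\in(\mathbb R\setminus\{0\})^\nu$ put

$$
Z_*(\varphi,x):=\sum_{i=1}^\nu a_i\Big(\cos\varphi_i,\,-\frac{\sin\varphi_i}{\omega_i^*}\Big)e_i(x),\qquad \varphi\in\mathbb T^\nu .
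$$

Then $Z_*(\omega^*t,x)$ is a standing wave of the linearized equations. Our goal is to continue it to a solution of (1.1).

For two-dimensional fluids this problem is well understood. Time periodic standing waves were found by Plotnikov–Toland [20] and Iooss–Plotnikov–Toland [14], and by Alazard–Baldi [1] with surface tension. Quasi-periodic ones were found by Berti–Montalto [6] with surface tension, and by Baldi–Berti–Haus–Montalto [2] for pure gravity.

In three dimensions, standing waves have long been studied by formal expansions and computation [22, 8]. Steady doubly periodic waves were constructed by Craig–Nicholls [9] and Iooss–Plotnikov [13]. The result closest to ours is due to Feola–Montalto–Terracina [12], who construct quasi-periodic *traveling* waves. Their solutions are functions of phases $\omega_it-\mathtt v_i\cdot x$, and conservation of momentum allows them to diagonalize the linearized operator. Standing waves are not of this form. To our knowledge, no quasi-periodic standing wave of a three-dimensional fluid was known.

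Our starting point is the work of Montalto [19] on the model $\partial_tu=\mathrm i(V(\omega t,x)|D|^M+\dots)u$ on the circle. For $M<1$ he removes, order by order, first the dependence on time and then the dependence on $x$. The second operation is specific to one space dimension. We show that the first one alone suffices to solve the nonlinear problem.

We now state the results. Consider tanks $(\kappa(\lambda),\beta(\lambda,\cdot))$ and modes $(e_i,\omega_i^*)$ depending smoothly on a parameter $\lambda$ in a bounded set $\mathcal O\subset\mathbb R^{\mathfrak p}$.

**Definition.** The modes $e_1,\dots,e_\nu$ *persist in* $\mathcal O$ if the following holds for every $a\in(\mathbb R\setminus\{0\})^\nu$, every $s$ and every $\delta>0$. For all sufficiently small $\varepsilon>0$ there is a measurable set $\mathcal G\subset\mathcal O$, with $|\mathcal O\setminus\mathcal G|\le\delta$, such that for $\lambda\in\mathcal G$ equation (1.1) has a solution

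$$
(\eta,\psi)=\varepsilon Z(\omega t,x),\qquad \|Z-Z_*\|_{H^s(\mathbb T^{\nu+d})}+|\omega-\omega^*|\le\delta .
$$

Here $\omega\in\mathbb R^\nu$ is Diophantine, $\eta$ is even in $t$ and $\psi$ is odd in $t$.

**Theorem 1.1 (Flat bottom).** *Let $d\geq 2$, fix any depth $\beta\equiv h>0$, and take $\lambda=\kappa$. The $d$ fundamental modes $e_i=\cos x_i$, with $(\omega_i^*)^2=\kappa_i\tanh(h\kappa_i)$, persist in every bounded open set $\mathcal O\subset(0,\infty)^d$.*

For $d=2$ the free surface is $\varepsilon(a_1\cos\omega_1t\cos x_1+a_2\cos\omega_2t\cos x_2)+o(\varepsilon)$.

**Theorem 1.2 (Any number of frequencies).** *Fix $h>0$ and $\kappa$, with $\kappa_1^2,\dots,\kappa_d^2$ rationally independent. Let $k^1,\dots,k^\nu$ be distinct vectors with positive integer components, and let*

$$
\beta(\lambda,x)=h+\sum_{j=1}^\nu\lambda_j\prod_{i=1}^d\cos(2k^j_ix_i).
$$

*The modes which equal $\prod_i\cos(k^j_ix_i)$ at $\lambda=0$ persist in a neighbourhood of $\lambda=0$.*

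By the Borel–Cantelli lemma, almost every tank in these families carries quasi-periodic standing waves of arbitrarily small amplitude.

Both theorems follow from a general one. Let $G_\lambda$ be the operator $G(0)$ of the tank $\lambda$. At a point $\lambda_0$ we assume:

- **(H1)** The numbers $(\omega_i^*)^2$ are distinct, simple eigenvalues of $G_{\lambda_0}$ on even functions, and $\lambda\mapsto\omega^*$ is a submersion.
- **(H2)** There is $\mathbf v\in\mathbb R^{\mathfrak p}$ with $\partial_{\mathbf v}\omega^*=\omega^*$ and $\partial_{\mathbf v}\kappa_i<2\kappa_i$ for all $i$.
- **(H3)** $\langle(\partial_{\mathbf v}G_\lambda) q,q\rangle<2\langle G_\lambda q,q\rangle$ for every even eigenfunction $q$ orthogonal to $1,e_1,\dots,e_\nu$.

Thus, in the direction $\mathbf v$, the excited frequencies grow at a common relative rate and all the others grow more slowly.

**Theorem 1.3.** *Under (H1)–(H3), the modes $e_1,\dots,e_\nu$ persist in a neighbourhood $\mathcal O_0$ of $\lambda_0$.*

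We do not prove linear stability. The case of more than $d$ frequencies over an exactly flat bottom also remains open.

### 1.1 Ideas of the proof

1. *Transport and tangential directions.* We include the Lagrangian map of the free surface among the unknowns. This removes the transport term from the linearized operator, as the straightening in [2] does. The tangential directions are split off by the triangular reduction of [18, 5].

2. *Time reduction.* The remaining vector field has order $1/2$, so the time derivative dominates commutators. As in [19], we make the vector field time independent up to a smoothing remainder. The normal form is a pseudo-differential operator with variable coefficients, and we know almost nothing about its eigenvalues.

3. *Non-resonance.* Hypotheses (H2) and (H3) make the self-adjoint linearized operator monotone along the rays $\omega=t\bar\omega$. This bounds the number of resonant values of an auxiliary parameter $\theta$. The use of monotonicity and of this count comes from Berti–Bolle [3, 4], within the multiscale method of Bourgain [7].

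4. *Multiscale analysis.* Those works also need a separation property of the singular sites, and the normal form replaces it here. Where $|\omega\cdot\ell+\theta|$ is large, only high space frequencies resonate, and for them different time frequencies $\ell$ are almost uncoupled. Where it is small, the resonant $\ell$ are few, and a cut-off can avoid them.

5. *Iteration.* We obtain an approximate inverse which enlarges Fourier supports only by a constant factor. We apply it many times with the linearization frozen, a device related to the iteration in [11]. No tame estimates are then needed.

Section 2 contains the preliminaries, and Sections 3–5 carry out steps 2–4. The approximate inverse is built in Section 6, and the theorems are proved in Section 7.

## 2. Pseudo-differential operators and the linearized equations

We write $\|\cdot\|_s$ for the norm of $H^s(\mathbb T^{\nu+d})$, $\|\cdot\|=\|\cdot\|_0$, and $H^s_x=H^s(\mathbb T^d)$. Fourier indices are $\mathbf n=(\ell,\xi)$, measured in the sup norm. The Fourier projector on a set $\Sigma$ is $1_\Sigma$, and $\Pi_\mu:=1_{\{|\mathbf n|\le\mu\}}$. We set $\partial_\omega:=\omega\cdot\partial_\varphi$ and

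$$
DC(\gamma):=\{\omega:\ |\omega\cdot\ell|\ge\gamma|\ell|^{-\nu}\ \ \forall\ell\ne0\},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \mathsf s=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$

All the operators below commute with the reflections $x_i\mapsto-x_i$, and we let them act on even functions. The parameter $\lambda$ ranges in a small closed ball $\mathcal O_1$ centred at $\lambda_0$.

### 2.1 Classes of operators

We denote by $OPS^k$ the Fréchet space of pseudo-differential operators of order $k$ on $\mathbb T^d$ depending smoothly on $\varphi$. Let $\mathrm{ad}^\alpha$ denote iterated commutators with the $\partial_{\varphi_i}$ and $\partial_{x_i}$. We say that $A(\varphi)\in\mathcal B^k$ if

$$
\sup_\varphi\|\mathrm{ad}^\alpha A\|_{H_x^{s+k+|\alpha|/2}\to H_x^s}<\infty\qquad\text{for all } \alpha \text{ and all } s\in\mathbb R .
$$

Clearly $OPS^k\subset\mathcal B^k$, $\mathcal B^k\mathcal B^{k'}\subset\mathcal B^{k+k'}$, and $\mathcal B^k$ is closed under adjoints.

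**Lemma 2.1.** *If $Y\in OPS^{1/2}$ and $Y+Y^*\in OPS^0$, then $e^{tY}\in\mathcal B^0$ for $|t|\le1$. Each seminorm is controlled by finitely many seminorms of $Y$ and $Y+Y^*$.*

*Proof.* Boundedness on $H^s_x$ is the usual energy estimate [21, §0.8]. By Duhamel's formula, each commutator with a derivative produces one factor of order $1/2$. ∎

We call a linear operator $A$ *local* if there are $\sigma_0,C_0$ such that, for all $s,j\ge0$ and $\mu\ge1$,

$$
\|Af\|_s\le C_s\|f\|_{s+\sigma_0},\qquad \|(1-\Pi_{C_0\mu})A\Pi_\mu f\|_s\le C_{s,j}\,\mu^{-j}\|f\| .
$$

We call $\sigma_0$ its loss.

**Lemma 2.2.** *The following operators and their products are local:*

- *elements of $\mathcal B^k$, with $C_0=2$;*
- *Fourier multipliers of polynomial growth;*
- *compositions with smooth diffeomorphisms of $\mathbb T^{\nu+d}$ which are $C^1$-close to the identity.*

*Each constant depends on finitely many seminorms.*

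*Proof.* The first bound follows from the Leibniz and chain rules. An element of $\mathcal B^k$ has matrix entries $O(\langle\xi'\rangle^{k+j/2}|\mathbf n-\mathbf n'|^{-j})$ for every $j$, which gives the second bound. For a composition, the entry with $|\mathbf n'|\le\mu$ and $|\mathbf n|\ge4\mu$ is an oscillatory integral whose phase has gradient at least $|\mathbf n|/2$. ∎

### 2.2 The functional equation

With $c=0$, system (1.1) reads $J\partial_t(\eta,\psi)+\nabla H=0$, where $H=\frac12\int(\psi G(\eta)\psi+\eta^2)\,dx$. Set

$$
B=\frac{G(\eta)\psi+\nabla_\kappa\eta\cdot\nabla_\kappa\psi}{1+|\nabla_\kappa\eta|^2},\qquad
V=\mathrm{diag}(\kappa)\,(\nabla_\kappa\psi-B\nabla_\kappa\eta).
$$

From now on $G$, $B$ and $V$ are evaluated at $\varepsilon Z$.

The unknown is $u=(Z,\zeta,\omega,c)$, where $X(\varphi,x)=x+\zeta(\varphi,x)$ will be the Lagrangian map. Compositions are taken at fixed $\varphi$. We solve $\mathcal F(u)=0$, where

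$$
\mathcal F_1:=J\partial_\omega Z+\varepsilon^{-1}\nabla H(\varepsilon Z)+(c,0),\qquad
\mathcal F_2:=\partial_\omega\zeta-V\circ X .
$$

A pair of functions is *reversible* if its first component is even in $\varphi$ and its second is odd. We use two real spaces.

- In $\mathcal X$, the pair $Z$ is reversible, its first component has zero average on $\mathbb T^{\nu+d}$, and $\zeta$ is even in $\varphi$.
- In $\mathcal Y$, the first entry is a reversible pair and the second is a vector field odd in $\varphi$.

Vector fields are equivariant under the reflections. Then $\mathcal F$ maps $\mathcal X$ to $\mathcal Y$, and $u_*(\lambda):=(Z_*,0,\omega^*,0)$ is a zero of $\mathcal F$ at $\varepsilon=0$.

The next lemma is proved in the Appendix.

**Lemma 2.3.** *There are $s_0=s_0(\nu,d)$ and $\delta_0>0$ such that the following holds for $\|u-u_*\|_{s_0}+\varepsilon\le\delta_0$.*

*(i) $\mathcal F$ is a $C^2$ function of $(u,\lambda,\varepsilon)$ with values in $L^2$, with bounded derivatives. It is bounded in $H^s$ when $u$ is bounded in $H^{s+s_0}$.*

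*(ii) If $u(\lambda)=\Pi_\mu u(\lambda)$ and $\|\partial_\lambda u\|_{s_0}\le C$, then $\|\mathcal F(u)\|_s+\|\partial_\lambda[\mathcal F(u)]\|_s\le C_s\mu^s$ for all $s\geq0$.*

### 2.3 The linearized operator

We use the shape derivative formula $G'(\eta)[\hat\eta]\psi=-G(B\hat\eta)-\operatorname{div}(V\hat\eta)$, see [16, Theorem 3.21]. In $\partial_Z\mathcal F_1[\hat\eta,\hat\psi]$, substitute $\hat\psi=w+B\hat\eta$ and add $B$ times the second row to the first. The result is

$$
\big(\mathsf a\hat\eta+\partial_\omega w+V\cdot\nabla w,\ \ Gw-\partial_\omega\hat\eta-\operatorname{div}(V\hat\eta)\big),\qquad \mathsf a:=1+\partial_\omega B+V\cdot\nabla B .
$$

Let $\mathsf j=\det DX$ and define

$$
\mathcal W(p,q):=(\hat\eta,\ q\circ X^{-1}+B\hat\eta),\qquad \hat\eta=(p/\mathsf j)\circ X^{-1}.
$$

This map preserves reversibility, and $\mathcal W^TJ\mathcal W=J$ for each $\varphi$. Since $\partial_\omega X=V\circ X+\mathcal F_2$, the chain rule gives

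$$
\mathcal W^T(\partial_Z\mathcal F_1)\mathcal W=J\partial_\omega+\mathcal H+\mathcal E,\qquad \mathcal H:=\mathrm{diag}(\tilde{\mathsf a},\tilde G). \tag{2.1}
$$

Here $\tilde{\mathsf a}=(\mathsf a\circ X)/\mathsf j$, and $\tilde Gq=\mathsf j\,(G(q\circ X^{-1}))\circ X$ is symmetric. The error $\mathcal E$ is a first order differential operator whose coefficients are linear in $\mathcal F_2$ and $D\mathcal F_2$.

Let $\mathsf T(\varphi):\mathbb R^{\nu+1}\to L^2_x\times L^2_x$ have the columns

$$
t_0=(0,1),\qquad t_i=\mathcal W^{-1}\partial_{\varphi_i}Z\quad(1\le i\le\nu).
$$

Let $P(\varphi)$ be the orthogonal projector on the span of the $t_i$ and the $Jt_i$. Let $P_\lambda$ be the orthogonal projector on $\mathrm{span}(1,e_1,\dots,e_\nu)$, acting on both components, and $P_\lambda^\perp=1-P_\lambda$.

At $u=u_*$, $\varepsilon=0$, the vectors $t_i,Jt_i$ are independent because all $a_i\neq0$, and $P=P_\lambda$. Nearby, Kato's operator [15, §I.4.6]

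$$
U:=\big(PP_\lambda+(1-P)P_\lambda^\perp\big)\big(1-(P-P_\lambda)^2\big)^{-1/2}
$$

is orthogonal, commutes with $J$, respects reversibility, and satisfies $UP_\lambda=PU$. Moreover $U-1$ has finite rank, with a kernel as regular as the $t_i$.

Fix $g_\sharp>0$ smaller than all the positive eigenvalues of $G_{\lambda_0}$, and define the symmetric operator

$$
\mathcal H_\sharp:=P_\lambda^\perp\big(U^T\mathcal HU+U^TJ\,\partial_\omega U\big)P_\lambda^\perp+\mathrm{diag}(1,g_\sharp)P_\lambda .
$$

On the range of $P_\lambda^\perp$, the operator $J\partial_\omega+\mathcal H_\sharp$ is the normal block of $U^T(J\partial_\omega+\mathcal H)U$. The last term only extends it to the whole space. At $u=u_*$, $\varepsilon=0$ we have

$$
\mathcal H_\sharp=\mathcal H_*:=\mathrm{diag}(1,G^\sharp_\lambda),\qquad G_\lambda^\sharp:=G_\lambda P_\lambda^\perp+g_\sharp P_\lambda>0 .
$$

The following lemma is also proved in the Appendix.

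**Lemma 2.4.** *(i) In the domain of Lemma 2.3, $\mathcal H_\sharp$ is a $C^2$ function of $(u,\lambda,\varepsilon)$, with bounded derivatives, with values in the bounded forms on $L^2_x\times H_x^{1/2}$, uniformly in $\varphi$.*

*(ii) $G_\lambda-|D|_\kappa$ is smoothing and depends smoothly on $\lambda$.*

*(iii) For smooth $u$, $\tilde G-\mathrm{Op}(\mathsf d)\in OPS^0$, where $\mathsf d$ is positive and homogeneous of degree one for $|\xi|\ge1$. The symbols $\tilde{\mathsf a}$ and $\mathsf d$, this remainder, and the smoothing operator $\mathcal H_\sharp-\mathcal H$ depend continuously on $(u,\lambda,\varepsilon)$ in the $C^\infty$ topologies.*

## 3. Regularization of the linearized vector field

Let $\Omega$ be the Fourier multiplier with a smooth positive symbol equal to $|\xi|_\kappa^{1/2}$ for $|\xi|\ge1$. For a frequency $\omega'$, possibly different from $\omega$, and for $\theta\in\mathbb R$, put

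$$
\mathcal L_\sharp(\theta):=J(\partial_{\omega'}+\mathrm i\theta)+\mathcal H_\sharp .
$$

This operator is symmetric on $\mathbb C^2$-valued functions.

**Theorem 3.1 (Normal form).** *Given $m\in\mathbb N$ and $\gamma,\delta\in(0,1)$, there are $S,\delta_1$ with the following property. Let $u$ be smooth, $\|u-u_*\|_S+\varepsilon\le\delta_1$, $\omega'\in DC(\gamma)$ and $|\omega'-\omega^*|\le1$. Then there is $\mathcal U\in\mathcal B^0$, with $\mathcal U^{-1}\in\mathcal B^{1/2}$, such that for all $\theta$*

$$
\mathcal L_\sharp(\theta)=J\,\mathcal U\mathcal D_\theta\,\mathcal U^{-1},\qquad
\mathcal D_\theta=\partial_{\omega'}+\mathrm i\theta-\mathrm i\mathsf s\Omega-\mathcal N-\mathcal R .
$$

*The operator $\mathcal N\in OPS^{1/2}$ is independent of $\varphi$, $\mathcal R\in\mathcal B^{-3m}$, and*

$$
\begin{gathered}
\|\mathcal Nv\|\le\delta\|\Omega v\|+C\|v\|,\qquad
|\mathcal N_{\xi\xi'}|\le C\langle\xi'\rangle^{1/2}\langle\xi-\xi'\rangle^{-m},\\
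|\mathcal R_{\mathbf n\mathbf n'}|\le\delta\big(\langle\ell-\ell'\rangle\langle\xi\rangle\langle\xi'\rangle\big)^{-m}.
\end{gathered}\tag{3.1}
$$

*The constant $C$, and the seminorms of $\mathcal U^{\pm1},\mathcal N,\mathcal R$ with $|s|,|\alpha|\le m$, are bounded independently of $\gamma$ and $\delta$.*

In the proof, $o(1)$ denotes a quantity tending to zero in the indicated Fréchet space as $u-u_*\to0$ in $C^\infty$ and $\varepsilon\to0$, uniformly in $\lambda$ and $\omega'$. Only finitely many seminorms have to be small, and this determines $S$ and $\delta_1$.

We have $\mathcal L_\sharp(\theta)=J(\partial_{\omega'}+\mathrm i\theta-\mathcal A)$ with $\mathcal A=J\mathcal H_\sharp$. A change of variables $\Phi(\varphi)$ replaces $\mathcal A$ by $\Phi^{-1}(\mathcal A\Phi-\partial_{\omega'}\Phi)$.

### 3.1 Reduction of the highest order

Let $\mathsf m=1+o(1)$ be a symbol of order zero equal to $(\tilde{\mathsf a}|\xi|_\kappa/\mathsf d)^{1/2}$ for $|\xi|\ge1$. Then $\mathrm{Op}(\mathsf m)$ is invertible, with inverse $1+o(1)$ in $OPS^0$. We conjugate by

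$$
\mathrm{diag}\big(1,\mathrm{Op}(\mathsf m)\Omega^{-1}\big)\begin{pmatrix}1&1\\ \mathrm i&-\mathrm i\end{pmatrix}.
$$

By Lemma 2.4 and symbolic calculus, the new vector field is

$$
\mathcal A=\mathrm i\mathsf s\,\mathrm{Op}(\varsigma)+\mathcal K+E .
$$

The symbol $\varsigma$ is real, equals $(\tilde{\mathsf a}\mathsf d)^{1/2}$ for $|\xi|\ge1$, and $\mathrm{Op}(\varsigma)-\Omega=o(1)$ in $OPS^{1/2}$. The operator $\mathcal K$ is smoothing and depends only on $\lambda$. Finally $E=o(1)$ in $OPS^0$.

All further changes of variables have the form $e^Y$, with $Y=o(1)$ as in Lemma 2.1. They give

$$
\mathcal A^+=e^{-Y}\mathcal Ae^Y-\int_0^1e^{-tY}(\partial_{\omega'}Y)e^{tY}\,dt. \tag{3.2}
$$

We expand (3.2) in iterated commutators, by Taylor's formula. In each case below, a commutator with $Y$ lowers the order by at least $1/2$. By Lemma 2.1, the integral remainders are then $o(1)$ in $\mathcal B^{-3m}$ if the expansion is long enough. The same is true of $e^{-Y}\mathcal Ke^Y-\mathcal K$ and of the conjugates of earlier remainders. We collect all these terms in $\mathcal R$.

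### 3.2 Reduction of the off-diagonal terms

Suppose that the off-diagonal part of $E$ has symbol $O=o(1)$ of order $-j/2$, with $j\ge0$. Let $Y$ be off-diagonal, with symbol

$$
Y_{+-}=-\frac{O_{+-}}{2\mathrm i\varsigma},\qquad Y_{-+}=\frac{O_{-+}}{2\mathrm i\varsigma}.
$$

It has order $-(j+1)/2$. The leading term of $[\mathcal A,Y]$ cancels $\mathrm{Op}(O)$, and all the other new terms in (3.2) have order at most $-(j+1)/2$. After finitely many steps the off-diagonal part of $E$ can be included in $\mathcal R$.

### 3.3 Time reduction

Suppose that $\mathcal A=\mathcal A_0+E_j+\mathcal K+\mathcal R$, where:

- $\mathcal A_0=\mathrm i\mathsf s\Omega+o(1)$ in $OPS^{1/2}$ is diagonal and independent of $\varphi$;
- $E_j=o(1)$ in $OPS^{(1-j)/2}$ is diagonal, with zero average in $\varphi$;
- $E_j+E_j^*=o(1)$ in $OPS^0$.

This holds for $j=0$ because $\varsigma$ is real. For $j\ge1$ the last condition is automatic.

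Take $Y=\partial_{\omega'}^{-1}E_j$. Its entries are scalar operators of order at most $1/2$, so a commutator of a diagonal operator with $Y$ gains half a derivative. In (3.2), $\partial_{\omega'}Y$ cancels $E_j$, and the remaining commutators have order at most $-j/2$. We add their average to $\mathcal A_0$ and call the rest $E_{j+1}$.

After finitely many steps $E_j$ can be included in $\mathcal R$. Set $\mathcal N=\mathcal A_0-\mathrm i\mathsf s\Omega+\mathcal K$, and let $\mathcal U$ be the product of the changes of variables. Then (3.1) holds, and Theorem 3.1 is proved. ∎

## 4. The non-resonance conditions

We fix the exponents

$$
b=\nu+d+3,\qquad \chi=4(b+3),\qquad \tau=\chi\nu+1,\qquad \sigma=2(\tau+\nu+4),
$$

and the scales $N_k=N_0^{\chi^k}$. For $u=(Z,\zeta,\omega,c)$, consider the Hermitian matrix

$$
\mathcal M_N(\theta):=\Pi_N\big(J(\partial_\omega+\mathrm i\theta)+\mathcal H_\sharp\big)\Pi_N .
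$$

Let $\Theta_k$ be the set of $\theta$ for which $\mathcal M_{N_k}(\theta)$ has an eigenvalue of modulus less than $N_k^{-\tau}$. We call $(u,\lambda)$ *non-resonant* if $\omega\in DC(\gamma)$ and, for every $k\geq0$,

$$
0\notin\Theta_k,\qquad \Theta_k\text{ is covered by at most }N_k^b\text{ intervals of length }N_k^{-\tau}. \tag{4.1}
$$

**Proposition 4.1.** *There is a cube $\mathcal O_0$ centred at $\lambda_0$, independent of $a$, with the following property. Let $N_0$ be large, and let $\varepsilon+\|u-u_*\|_{C^1(\mathcal O_1;H^{s_0})}$ be small. Then $(u(\lambda),\lambda)$ is non-resonant for all $\lambda\in\mathcal O_0$ outside a set of measure $C(\gamma+N_0^{-1})$. The constant $C$ is independent of $\gamma,N_0,u,\varepsilon$.*

**Lemma 4.2.** *There are $c_0>0$ and a real antisymmetric operator $Y$, with finitely many nonzero Fourier entries, such that at $\lambda_0$*

$$
\partial_{\mathbf v}G^\sharp+[G^\sharp,Y]\le(2-2c_0)G^\sharp .
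$$

*Proof.* Put $A=\partial_{\mathbf v}G^\sharp$. Up to bounded operators, $A=\partial_{\mathbf v}|D|_\kappa$ and $G^\sharp=|D|_\kappa$. By (H2), there are $c_1>0$ and $M$ such that $A\le(2-c_1)G^\sharp$ as forms on the spectral subspace $\{G^\sharp>M\}$.

On each of the finitely many other eigenspaces, $A<2G^\sharp$ as forms. This follows from (H3), except on the range of $P_\lambda$. There the form of $A$ vanishes, because the eigenvalue $g_\sharp$ is constant.

In an eigenbasis with eigenvalues $g_j$, set $Y_{jk}=-A_{jk}/(g_j-g_k)$ if $g_j\ne g_k$ and $\min(g_j,g_k)\le M$. Set $Y_{jk}=0$ otherwise. Then $[G^\sharp,Y]$ cancels all the blocks of $A$ between the subspaces just considered, which gives the inequality. Since $Y$ is smoothing, the inequality survives a Fourier truncation of $Y$, with a smaller constant. ∎

*Proof of Proposition 4.1.* Choose $\mathfrak p-\nu$ linear functions $\lambda'$, vanishing on $\mathbf v$, such that $(\omega^*,\lambda')$ are coordinates near $\lambda_0$. Then $(\omega(\lambda),\lambda')$ are also coordinates, with uniform bounds. We take a small fixed ball in these coordinates, and $\mathcal O_0$ so small that its image lies in the ball. The condition $\omega\in DC(\gamma)$ excludes a set of measure $C\gamma$.

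Foliate the ball by the segments $\omega=t\bar\omega$, $\lambda'=\mathrm{const}$, with $t$ close to $1$. Along them $t\,d\lambda/dt$ is close to $\mathbf v$. Fix $\bar\theta\in\mathbb R$ and define

$$
\mathcal Y_0=\tfrac{1-c_0}{2}\,\mathsf s+Y,\qquad \mathcal S(t)=e^{\mathcal Y_0\log t},\qquad \mathcal C(t)=t^{-1}\mathcal S^*\mathcal M_N(t\bar\theta)\mathcal S .
$$

The operator $\mathcal S$ is symplectic, and it commutes with $\partial_\varphi$ and, for large $N$, with $\Pi_N$. Hence the part of $\mathcal C$ containing $J$ is independent of $t$, and

$$
t^2\mathcal C'=\mathcal S^*\Pi_N\Big(t\frac{d\mathcal H_\sharp}{dt}-\mathcal H_\sharp+\mathcal Y_0^*\mathcal H_\sharp+\mathcal H_\sharp\mathcal Y_0\Big)\Pi_N\mathcal S .
$$

By Lemma 2.4(i), the bracket is close, as a form on $L_x^2\times H_x^{1/2}$, to

$$
\mathrm{diag}\big(-c_0,\ \partial_{\mathbf v}G^\sharp+[G^\sharp,Y]-(2-c_0)G^\sharp\big)\le-c_0\mathcal H_* .
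$$

Thus $\mathcal C'\le-c_2$, with $c_2>0$ independent of $N$ and $\bar\theta$. Each of the $O(N^{\nu+d})$ ordered eigenvalues of $\mathcal C$ decreases at least at this rate. So $\mathcal M_N(t\bar\theta)$ has an eigenvalue in $[-2N^{-\tau},2N^{-\tau}]$ only for a set of $t$ of measure $CN^{\nu+d-\tau}$.

Taking $\bar\theta=0$, we see that the first condition in (4.1) excludes a set of measure $C/N_k$.

For $|\theta|\ge CN$ there is no small eigenvalue, since $\|\mathcal M_N(0)\|\le CN$. We integrate in $\bar\theta$ and apply Markov's inequality. For $\lambda$ outside a set of measure $C/N$, the $\theta$ with an eigenvalue in $[-2N^{-\tau},2N^{-\tau}]$ form a set of measure at most $N^{b-\tau}$. The eigenvalues are $1$-Lipschitz in $\theta$. So, for $N=N_k$, this set contains every interval of a grid of mesh $N^{-\tau}$ which meets $\Theta_k$. This gives the second condition in (4.1). Summing over $k$ concludes the proof. ∎

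## 5. Multiscale analysis

We keep the setting of Theorem 3.1 and write $\vartheta_\ell=\theta+\omega'\cdot\ell$. We assume that, for $0\le k\le n$, there are sets $\Theta_k$ satisfying (4.1) such that

$$
\big\|\big(\Pi_{N_k}\mathcal L_\sharp(\theta)\Pi_{N_k}\big)^{-1}\big\|\le2N_k^\tau\qquad\text{for }\theta\notin\Theta_k. \tag{5.1}
$$

**Proposition 5.1.** *There is a constant $C_*$ with the following property. Given $A\ge\nu+1$, choose $m$ large, then $N_0>1/\gamma$ large, and then $\delta$ small. If $k\le n$, $N=N_k$, $\theta\notin\Theta_k$ and $N^{1/4}\le\mu\le N/C_*$, then*

$$
\|\Pi_\mu v\|\le N^\sigma\|\Pi_{C_*\mu}\mathcal D_\theta v\|+N^{-A}\|v\|\qquad\text{for all }v\in L^2. \tag{5.2}
$$

Note that $\sigma$ does not depend on $A$. Below, $m'$ denotes an exponent, changing from line to line, which can be made arbitrarily large by taking $m$ large.

**Lemma 5.2.** *If $N=N_k$, $\theta\notin\Theta_k$ and $v=\Pi_{N/3}v$, then $\|v\|\le N^{\tau+1}\|\mathcal D_\theta v\|$.*

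*Proof.* Let $w=\mathcal Uv$. By Lemma 2.2, $\|(1-\Pi_N)w\|_1\le N^{-m'}\|v\|$. Since $\mathcal L_\sharp(\theta)w=J\mathcal U\mathcal D_\theta v$, (5.1) gives

$$
\|\Pi_Nw\|\le CN^\tau\big(\|\mathcal D_\theta v\|+N^{-m'}\|v\|\big).
$$

Finally, $\|v\|\le C\|w\|_{1/2}\le CN^{1/2}\|\Pi_Nw\|+N^{-m'}\|v\|$. ∎

**Lemma 5.3 (Elliptic regions).** *There is $C_1\ge2$ with the following property. Let $\Lambda$ be large and $\Sigma\subset\{|\xi|\le\Lambda\}$. Suppose that one of the following holds on $\Sigma$:*

*(a) $|\vartheta_\ell|\ge C_1\Lambda^{1/2}$;*

*(b) $|\xi|\ge\Lambda/4$ and $|\vartheta_\ell|\le\Lambda^{1/2}/C_1$.*

*Then $\|1_\Sigma v\|\le\|1_{\Sigma'}\mathcal D_\theta v\|+\Lambda^{-m'}\|v\|$, where $\Sigma'$ is the $\Lambda^{1/4}$-neighbourhood of $\Sigma$.*

*Proof.* If $C_1$ is large, then $|\vartheta_\ell\pm\Omega(\xi)|\ge c\Lambda^{1/2}$ on $\Sigma'$, for a fixed $c>0$. Let $\Sigma_j$ be the $j\Lambda^{1/8}$-neighbourhood of $\Sigma$, for $j\le\Lambda^{1/8}$. By (3.1) and Schur's test,

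$$
\|1_{\Sigma_j}(\mathcal N+\mathcal R)v\|\le C(\delta\Lambda^{1/2}+1)\|1_{\Sigma_{j+1}}v\|+\Lambda^{-m'}\|v\| .
$$

For small $\delta$ and large $\Lambda$ it follows that

$$
\|1_{\Sigma_j}v\|\le\tfrac12\|1_{\Sigma'}\mathcal D_\theta v\|+\tfrac12\|1_{\Sigma_{j+1}}v\|+\Lambda^{-m'}\|v\| .
$$

Iterating this inequality gives the claim. ∎

**Lemma 5.4 (Cut-offs).** *Let $L$ be large, $\Lambda\ge L^{1/4}$ and $F,W\subset\mathbb Z^\nu$. Let $\Gamma$ be the projector on $\{\ell\in F,\ |\xi|\le\Lambda\}$. Let $\partial F$ be the set of sites within distance $L^{1/8}$ of both $F$ and its complement. Then*

$$
\|1_W[\mathcal D_\theta,\Gamma]v\|\le C\Lambda^{1/2}\|1_{\Sigma_1}v\|+C\|1_{\Sigma_2}v\|+L^{-m'}\|v\|,
$$

*where*

$$
\begin{aligned}
\Sigma_1&=\{\ell\in F\cap W,\ \Lambda/2\le|\xi|\le2\Lambda\},\\
\Sigma_2&=\{\ell\in\partial F,\ \mathrm{dist}(\ell,W)\le L^{1/8},\ |\xi|\le L^{1/4}\}.
\end{aligned}
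$$

*Proof.* Only $\mathcal N$ and $\mathcal R$ contribute to the commutator.

Since $\mathcal N$ is diagonal in $\ell$, we have $[\mathcal N,\Gamma]=1_F[\mathcal N,1_{\{|\xi|\le\Lambda\}}]$. A nonzero entry with $|\xi'|\notin[\Lambda/2,2\Lambda]$ has $|\xi-\xi'|\ge\max(\Lambda,|\xi'|)/2$. By (3.1), such entries contribute $L^{-m'}\|v\|$.

The entries of $[\mathcal R,\Gamma]$ also contribute $L^{-m'}\|v\|$, except for those with $|\xi|,|\xi'|\le L^{1/4}$ and $|\ell-\ell'|\le L^{1/8}$. Such an entry vanishes unless exactly one of $\ell,\ell'$ lies in $F$, and then $\ell'\in\partial F$. ∎

*Proof of Proposition 5.1.* Put $C_*=3C_1^4$. We argue by induction on $k$, and we describe the inductive step first. Let $k\ge1$ and $L=N_{k-1}$, so that $N=L^\chi$ and $\mu\ge L^{b+3}$. Set

$$
\mathfrak e:=\|\Pi_{C_*\mu}\mathcal D_\theta v\|+L^{-m'}\|v\|,\qquad W=\{|\ell|\le2\mu\}.
$$

Whenever we use Lemma 5.3 below, $\Lambda\ge L^{1/4}$ and $\Sigma'\subset\{|\mathbf n|\le C_*\mu\}$. Its conclusion is therefore $\|1_\Sigma v\|\le\mathfrak e$.

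*Step 1: isolating the low frequencies.* Let $w=\Gamma v$, with $F=\{|\vartheta_\ell|\le L^{1/4}\}$ and $\Lambda=L^{3/4}$. In Lemma 5.4, the set $\Sigma_1$ is of type (b). On $\partial F$ we have $|\vartheta_\ell|\ge L^{1/4}/2$, so $\Sigma_2$ is of type (a). Hence

$$
\|1_W\mathcal D_\theta w\|\le L\,\mathfrak e. \tag{5.3}
$$

*Step 2: an annulus without resonances.* For distinct $\ell,\ell'\in W$ we have $|\vartheta_\ell-\vartheta_{\ell'}|\ge\gamma N^{-\nu}>L^{-\tau}$. By (4.1), at most $L^b$ sites of $W$ have $\vartheta_\ell\in\Theta_{k-1}$. Since $\mu\ge L^{b+3}$, there is $\rho\in[\mu+2L^2,\,2\mu-2L^2]$ such that the annulus $\big||\ell|-\rho\big|\le L^2$ contains none of them.

Let $\ell$ belong to this annulus. Translation by $\ell$ conjugates $\mathcal D_\theta$ to $\mathcal D_{\vartheta_\ell}$. We apply (5.2) at the scale $L$, with radius $L/C_*$, to the restriction of $w$ to $\{|\ell'-\ell|\le2L\}$. The restriction changes $\mathcal D_\theta w$ on $\{|\ell'-\ell|\le L\}$ by at most $L^{-m'}\|v\|$. Write $w_\ell\in L^2_x$ for the Fourier coefficients of $w$ in $\varphi$. By (5.3) and $A\ge\nu+1$,

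$$
\|w_\ell\|\le2L^{\sigma+1}\mathfrak e+\tfrac12\max_{|\ell'-\ell|\le2L}\|w_{\ell'}\| .
$$

We iterate this inequality $\lfloor L/4\rfloor$ times and obtain

$$
\|w_\ell\|\le CL^{\sigma+1}\mathfrak e\qquad\text{for }\big||\ell|-\rho\big|\le L. \tag{5.4}
$$

*Step 3: cutting along the annulus.* We now use the cut-off $\Gamma$ with

$$
F=\{|\ell|\le\rho,\ |\vartheta_\ell|\le C_1\mu^{1/2}\},\qquad \Lambda=C_1^4\mu,
$$

and apply Lemma 5.4 with $\mathbb Z^\nu$ in place of $W$. The set $\Sigma_1$ is of type (b). The part of $\Sigma_2$ where $|\vartheta_\ell|\ge L^{1/4}/2$ is of type (a). On the rest of $\Sigma_2$ we have $v=w$ and $\big||\ell|-\rho\big|\le L$, so (5.4) applies. Therefore

$$
\|\mathcal D_\theta\Gamma v\|\le CN^\nu L^{\sigma+1}\mathfrak e .
$$

Since $\Gamma v$ is supported in $|\mathbf n|\le N/3$, Lemma 5.2 applies to it. The remaining part $\Pi_\mu(1-\Gamma)v$ is supported in a set of type (a). Hence

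$$
\|\Pi_\mu v\|\le CN^{\tau+\nu+1}L^{\sigma+1}\mathfrak e\le N^\sigma\mathfrak e .
$$

This is (5.2), provided that $m'\ge\chi(\sigma+A)$.

For $k=0$ we perform only Step 3, with $\rho=2\mu$ and $N^{-m'}$ in place of $L^{-m'}$. The commutator with $\mathcal N$ is treated as before. For the other one we use $\|[\mathcal R,\Gamma]\|\le C\delta$ and take $\delta\le N_0^{-\sigma-A}$. ∎

## 6. The approximate inverse

**Proposition 6.1.** *There is $\sigma_1=\sigma_1(\nu,d)$ with the following property. For every $\gamma$ and every sufficiently large $N_0$, there are $S,\delta_1,K_1,C_0,n_1$ such that the following holds. Let $N=N_n$ with $n\ge n_1$, and let $u\in\mathcal X$ be smooth. Suppose that*

$$
\|u-u_*\|_S+\varepsilon\le\delta_1,\qquad \|\mathcal F(u)\|+\|u-u'\|_{s_0}\le N^{-K_1},
$$

*where $(u',\lambda)$ is non-resonant. Then for every $\mu\in[N^{1/4},N^{1/2}]$ there is a linear map $T_\mu:\Pi_\mu\mathcal Y\to\Pi_{C_0\mu}\mathcal X$ with*

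$$
\|T_\mu f\|_{s_0}\le N^{\sigma_1}\|f\|,\qquad \|\mathcal F'(u)T_\mu f-f\|\le N^{-2}\|f\|. \tag{6.1}
$$

*Proof.* Let $\omega'$ be the frequency of $u'$, and normalize $\|f\|=1$. We write $g\approx0$ if $\|g\|_s\le N^{-j}$, where $s$ and $j$ can be made as large as required by choosing $A,m,S,K_1$ large.

The construction uses one operator of norm $O(N^\sigma)$ and a fixed number of local operators, whose losses depend only on $\nu$ and $d$. So the required $s$ and $j$, and the exponent $\sigma_1$, depend only on $\nu$ and $d$. By Lemma 2.3(i) and interpolation, $\mathcal F(u)\approx0$. Also $\omega\approx\omega'$.

*Step 1: the normal operator.* By Lemma 2.4(i), the matrices $\Pi_{N_k}\mathcal L_\sharp(\theta)\Pi_{N_k}$, $k\le n$, differ from the matrices $\mathcal M_{N_k}(\theta)$ of $u'$ by at most $CN^{1-K_1}$. Hence (5.1) holds, and (5.2) holds at $\theta=0$.

Let $g=\Pi_{\mu'}g$, with $\mu\le\mu'\le C\mu$, and put $\Pi=\Pi_{C_*\mu'}$. By (5.2), the functional $v\mapsto\langle v,g\rangle$ has norm at most $\sqrt2\|g\|$ for the Hilbert norm

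$$
\big(N^{2\sigma}\|\Pi\mathcal D_0v\|^2+N^{-2A}\|v\|^2\big)^{1/2}.
$$

The Riesz theorem gives $y=\Pi y$ and $e$, both linear in $g$, with

$$
g=\mathcal D_0^*y+e,\qquad \|y\|\le\sqrt2N^\sigma\|g\|,\qquad \|e\|\le\sqrt2N^{-A}\|g\| .
$$

Since $\mathcal D_0^*$ is local, $e$ is also small in higher norms.

The operator $\mathcal L_\sharp:=\mathcal L_\sharp(0)$ is symmetric, so Theorem 3.1 gives $\mathcal L_\sharp J(\mathcal U^{-1})^*=(\mathcal U^{-1})^*\mathcal D_0^*$. Suppose that $h$ is obtained from $f$ by local operators. Take $g=\Pi_{C\mu}\mathcal U^*h$ and $v=J(\mathcal U^{-1})^*y$. Then $\mathcal L_\sharp v\approx h$.

Now $\mathcal L_\sharp$ commutes with complex conjugation, with the reversing involution, and with $P_\lambda$. If $h$ is real, reversible and in the range of $P_\lambda^\perp$, we can therefore project $v$ so that it has the same properties.

*Step 2: the tangential directions.* Put $\mathcal L=J\partial_{\omega'}+\mathcal H$. By (2.1) and $\mathcal W^TJ=J\mathcal W^{-1}$, the first linearized equation reduces, for $\hat Z=\mathcal Ww$, to

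$$
\mathcal Lw+J\mathsf T\,(\hat c,\hat\omega)\approx h:=\mathcal W^Tf_1. \tag{6.2}
$$

Differentiating $\mathcal F_1$ in $\varphi$ gives $\mathcal Lt_i\approx0$ for $i\ge1$, and $\mathcal Lt_0=0$. For every $w$,

$$
\partial_{\omega'}(\mathsf T^TJw)=\mathsf T^T\mathcal Lw-(\mathcal L\mathsf T)^Tw. \tag{6.3}
$$

The first component of each $t_i$ is odd in $\varphi$ and the second is even. So $\mathsf T^TJ\mathsf T$ and $\mathsf T^Th$ are odd in $\varphi$ and have zero average. In particular, (6.3) implies $\mathsf T^TJ\mathsf T\approx0$.

Define

$$
y_1=\partial_{\omega'}^{-1}(\mathsf T^Th),\qquad w_1=-J\mathsf T(\mathsf T^T\mathsf T)^{-1}y_1 .
$$

By Step 1 there is $v=P_\lambda^\perp v$ with $\mathcal L_\sharp v\approx P_\lambda^\perp U^T(h-\mathcal Lw_1)$. Let $h_1=h-\mathcal L(w_1+Uv)$.

By the definition of $\mathcal H_\sharp$, we have $(1-P)h_1\approx0$. Since $\mathsf T^TJ(w_1+Uv)=y_1$, (6.3) gives $\mathsf T^Th_1\approx0$. Together with $\mathsf T^TJ\mathsf T\approx0$, this shows that

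$$
h_1\approx J\mathsf Ty_2,\qquad y_2:=(\mathsf T^T\mathsf T)^{-1}(J\mathsf T)^Th_1 .
$$

The function $y_2$ is even in $\varphi$. Let $(\hat c,\hat\omega)$ be its average, and put $y_3=\partial_{\omega'}^{-1}(y_2-(\hat c,\hat\omega))$. Since $\mathcal L(\mathsf Ty_3)\approx J\mathsf T\partial_{\omega'}y_3$, the reversible pair

$$
w=w_1+Uv+\mathsf Ty_3
$$

solves (6.2). Moreover $\int\hat\eta\,dx=-t_0^TJw\approx-(y_1)_0$, and $y_1$ has zero average. So the average of $\hat\eta$ is $\approx0$.

*Step 3: the Lagrangian map.* For $\hat\zeta=DX\,z$, the linearization of $\mathcal F_2$ is

$$
DX\,\partial_\omega z+(D\mathcal F_2)z+\hat\omega\cdot\partial_\varphi\zeta-(\partial_ZV[\hat Z])\circ X .
$$

The second term is $\approx0$. We set

$$
z=\partial_{\omega'}^{-1}\Big[(DX)^{-1}\big(f_2-\hat\omega\cdot\partial_\varphi\zeta+(\partial_ZV[\hat Z])\circ X\big)\Big].
$$

This is legitimate because the bracket is odd in $\varphi$.

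Finally, let $T_\mu f$ be $\Pi_{C_0\mu}(\hat Z,\hat\zeta,\hat\omega,\hat c)$, with the average of $\hat\eta$ removed. By Lemma 2.2, the truncation error is $\approx0$ for a suitable $C_0$. This proves (6.1). ∎

## 7. Proof of Theorems 1.1, 1.2, 1.3

### 7.1 Proof of Theorem 1.3

Fix $a$, $s$ and $\delta$. Choose $\gamma$ small and $N_0$ large, so that the measure in Proposition 4.1 is less than $\delta/2$ and Proposition 6.1 applies. We may assume $S\ge\max(s,s_0)$. Put

$$
K=K_1+S+2\sigma_1+6 .
$$

We then choose a large initial index $n_0\geq n_1$, and finally $\varepsilon$.

For $n\ge n_0$ we construct maps $u_n\in C^1(\mathcal O_1;\Pi_{N_n^{1/4}}\mathcal X)$ and decreasing sets $\mathcal Q_n$. Each $\mathcal Q_n$ is a finite union of cubes with disjoint interiors, and

$$
\|\mathcal F(u_n)\|+\|\partial_\lambda[\mathcal F(u_n)]\|\le N_n^{-K}\qquad\text{on }\mathcal Q_n. \tag{7.1}
$$

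We start with $\mathcal Q_{n_0}=\mathcal O_0$, and with $u_{n_0}$ equal to the Fourier truncation of $u_*$. Since $u_*$ is smooth and solves the equation at $\varepsilon=0$, (7.1) holds when $n_0$ is large and $\varepsilon$ is small.

*The iterative step.* Let $N=N_n$. Divide each cube of $\mathcal Q_n$ into equal cubes of side $r\in[\frac12N^{-\sigma_1-2},N^{-\sigma_1-2}]$. Call such a cube $Q$ *active* if it contains a point $\lambda_Q$ where $u_n(\lambda_Q)$ admits maps $T_\mu$ as in (6.1), for all $\mu\in[N^{1/4},N^{1/2}]$. We fix these maps, so that they are independent of $\lambda\in Q$.

Let $I\ge\chi K+\sigma_1+3$ be a fixed integer. For $0\le i<I$ and $\lambda\in Q$, define

$$
\mu_i=N^{\frac14+\frac{i+1}{4(I+1)}},\qquad u^0=u_n,\qquad u^{i+1}=u^i+w^i,\qquad w^i=-T_{\mu_i}\Pi_{\mu_i}\mathcal F(u^i).
$$

We use the norms $|f|_s=\sup_Q(\|f\|_s+r\|\partial_\lambda f\|_s)$ and put $\rho_i=|\mathcal F(u^i)|_0$. Then $|w^i|_{s_0}\le N^{\sigma_1}\rho_i$. With $\mathcal F'_Q$ the derivative at $(u_n(\lambda_Q),\lambda_Q)$,

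$$
\begin{aligned}
\mathcal F(u^{i+1})={}&(1-\Pi_{\mu_i})\mathcal F(u^i)+(1-\mathcal F_Q'T_{\mu_i})\Pi_{\mu_i}\mathcal F(u^i)\\
&+\int_0^1\big(\mathcal F'(u^i+tw^i)-\mathcal F'_Q\big)w^i\,dt .
\end{aligned}
$$

The Fourier support of $u^i$ is smaller than $\mu_i$ by a fixed positive power of $N$. By Lemma 2.3(ii), the first term is $O(N^{-j})$ for every $j$. By (6.1) and Lemma 2.3(i),

$$
\rho_{i+1}\le\Big[N^{-2}+CN^{\sigma_1}\Big(r+N^{\sigma_1}\sum_{l\le i}\rho_l\Big)\Big]\rho_i+O(N^{-j}).
$$

Since $\rho_0\le 2N^{-K}$, induction gives $\rho_i\le2N^{-K-i}$ for $i\le I$, when $N$ is large. The same induction keeps $u^i$ in the domain of Lemma 2.3, with bounded derivative in $\lambda$. Thus $u^I$ satisfies (7.1) on $Q$ with $N_{n+1}$ in place of $N_n$. Its Fourier support lies in $|\mathbf n|\le N^{1/2}\le N_{n+1}^{1/4}$.

Let $Q'$ be the cube $Q$ shrunk about its centre by the factor $1-1/N$. Let $\phi_Q$ be a cut-off supported in $Q$, equal to one on $Q'$, with $|\partial_\lambda\phi_Q|\le CN/r$. Set

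$$
u_{n+1}=u_n+\sum_{Q\text{ active}}\phi_Q\,(u^I-u_n),\qquad \mathcal Q_{n+1}=\bigcup_{Q\text{ active}}Q' .
$$

Then (7.1) holds at the step $n+1$, and

$$
\|u_{n+1}-u_n\|_{C^1(\mathcal O_1;H^S)}\le N_n^{S+2\sigma_1+4-K}=N_n^{-K_1-2}. \tag{7.2}
$$

*Conclusion.* By (7.2), $u_n$ converges in $C^1(\mathcal O_1;H^S)$ to a limit $u_\infty$. All the $u_n$ are arbitrarily close to $u_*$ in this space if $n_0$ is large.

Let $\mathcal G$ be the set of $\lambda\in\mathcal O_0$ such that $(u_\infty(\lambda),\lambda)$ is non-resonant and $\lambda$ lies in none of the layers $Q\setminus Q'$. These layers have total measure at most $C\sum_{n\ge n_0}N_n^{-1}$. By Proposition 4.1, $|\mathcal O_0\setminus\mathcal G|\le\delta$.

Suppose that $\lambda\in\mathcal G\cap\mathcal Q_n$. By (7.1) and (7.2), Proposition 6.1 applies with $u=u_n(\lambda)$ and $u'=u_\infty(\lambda)$. So a cube containing $\lambda$ is active, and $\lambda\in\mathcal Q_{n+1}$. Hence $\mathcal G\subset\bigcap_n\mathcal Q_n$, and $\mathcal F(u_\infty)=0$ on $\mathcal G$.

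The equation $\mathcal F_1=0$ says that $\varepsilon Z(\omega t,x)$ solves (1.1), with Bernoulli constant $\varepsilon c$. The integral $\int\eta\,dx$ is conserved and has zero time average, so it vanishes. ∎

### 7.2 Proof of Theorem 1.1

The even eigenfunctions are $\prod_i\cos k_ix_i$, with $k_i\ge0$. Their eigenvalues are $g_k=|k|_\kappa\tanh(h|k|_\kappa)$. Hypothesis (H1) holds whenever the $\kappa_i^2$ are rationally independent.

The function

$$
\phi(z):=\frac{d\log(z\tanh hz)}{d\log z}=1+\frac{2hz}{\sinh2hz}
$$

is strictly decreasing and larger than one. Choose $\mathbf v$ so that $\partial_{\mathbf v}\log\kappa_i=2/\phi(\kappa_i)$. Then (H2) holds.

If $k$ is neither zero nor a coordinate unit vector, then $|k|_\kappa>\kappa_i$ whenever $k_i\ne0$. Hence

$$
\partial_{\mathbf v}\log g_k=2\sum_i\frac{\kappa_i^2k_i^2}{|k|_\kappa^2}\,\frac{\phi(|k|_\kappa)}{\phi(\kappa_i)}<2,
$$

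which is (H3). So Theorem 1.3 applies near almost every point of $\mathcal O$. Finitely many of the resulting neighbourhoods cover $\mathcal O$ up to a set of arbitrarily small measure. ∎

### 7.3 Proof of Theorem 1.2

At $\lambda=0$ all the even eigenvalues are simple. Let $q_k=\prod_i\cos k_ix_i$. The form $\langle G_\lambda q,q\rangle$ is the Dirichlet integral of the potential. Differentiating it with respect to the bottom gives

$$
\langle(\partial_{\lambda_j}G_\lambda)q_k,q_k\rangle=\cosh^{-2}(h|k|_\kappa)\int|\nabla_\kappa q_k|^2\prod_i\cos(2k_i^jx_i)\,dx .
$$

The function $|\nabla_\kappa q_k|^2$ is a linear combination of the products $\prod_{i\in\mathcal I}\cos2k_ix_i$, where $\mathcal I\subset\{1,\dots,d\}$. All the $k_i^j$ are positive, so the integral vanishes unless $k=k^j$. In that case it is nonzero, because the full product has coefficient $-2^{-d}|k|_\kappa^2$.

Thus $\partial_\lambda\omega^*$ is diagonal and invertible, while the other eigenvalues are stationary and $\kappa$ is constant. Hypotheses (H1)–(H3) follow, and Theorem 1.3 applies. ∎

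## 8. Appendix: the Dirichlet–Neumann operator

We prove Lemmas 2.3 and 2.4. The arguments are standard; see [16, 17], and [12] for quantitative estimates over a flat bottom.

Write $\tilde\eta=\varepsilon\eta\circ X$ and $\tilde\beta=\beta\circ X$. Parametrize the fluid by

$$
(x,z)\mapsto\big(X,\ \tilde\eta+z(\tilde\eta+\tilde\beta)\big),\qquad -1<z<0 .
$$

Then

$$
\langle\tilde Gq,q\rangle=\min\Big\{\int \mathsf Q\nabla\Phi\cdot\nabla\Phi:\ \Phi|_{z=0}=q\Big\}.
$$

The positive matrix $\mathsf Q$ is a smooth function of $z,\kappa,\tilde\eta,\tilde\beta,\zeta$ and their first $x$-derivatives. The operator $G$ is the case $X=\mathrm{id}$.

By the Lax–Milgram theorem, $\mathsf Q\mapsto\tilde G$ is analytic from $L^\infty$ to the bounded operators $H_x^{1/2}\to H_x^{-1/2}$. Its derivatives are bounded on bounded, uniformly positive sets. This map commutes with translations in $(\varphi,x)$. Hence $\mathrm{ad}^\alpha\tilde G$ is a finite sum of terms

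$$
d^k\tilde G\,[\partial^{\alpha_1}\mathsf Q,\dots,\partial^{\alpha_k}\mathsf Q],\qquad \alpha_1+\dots+\alpha_k=\alpha .
$$

By Sobolev embedding, $G\psi$, $B$, $V$ and $\mathsf a$ are therefore smooth functions of $(u,\lambda,\varepsilon)$, with a fixed loss of derivatives. Composition with $X$ is a $C^2$ operation, again with a fixed loss. Also $\varepsilon^{-1}\nabla H(\varepsilon Z)=\int_0^1\nabla^2H(t\varepsilon Z)Z\,dt$. This proves Lemma 2.3(i) and, by the formula for $U$, Lemma 2.4(i).

If $u=\Pi_\mu u$, then $\|\partial^\alpha u\|_{s_0}\le\mu^{|\alpha|}\|u\|_{s_0}$, and the same holds for $\partial_\lambda u$. Inserting these bounds in the sum above and in the chain rule gives Lemma 2.3(ii).

For Lemma 2.4(ii), let $\phi(y)$ be a cut-off equal to one near $y=0$ and zero near the bottom. The potential differs from $\phi(y)e^{y|D|_\kappa}q$ by the solution of an elliptic problem with zero boundary data. Its source is smoothing in $q$ and smooth in $\lambda$.

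For Lemma 2.4(iii), use the coordinates $(X,\tilde\eta+z)$ near the surface. In them $\mathsf Q$ is independent of $z$. The characteristic equation

$$
\mathsf Q_{zz}\mathsf y^2+2\mathrm i\,\mathsf y\,\mathsf Q_{zx}\cdot\xi-\mathsf Q_{xx}\xi\cdot\xi=0
$$

has a simple root $\mathsf y$ with $\operatorname{Re}\mathsf y\ge c|\xi|$. We expand the potential with trace $e^{\mathrm ix\cdot\xi}$ as

$$
e^{\mathrm ix\cdot\xi+z\mathsf y}\sum_{j\ge0}|\xi|^{-j}p_j(|\xi|z),\qquad p_0=1,\qquad p_j(0)=0\ \ (j\ge1).
$$

Each $p_j$ is a polynomial, found from the previous ones by solving a constant coefficient differential equation. Its coefficients are smooth functions of $\xi/|\xi|$ and of finitely many derivatives of $\mathsf Q$. The conormal derivative of this expansion is a classical symbol with principal part

$$
\mathsf d=\big(\mathsf Q_{zz}\,\mathsf Q_{xx}\xi\cdot\xi-(\mathsf Q_{zx}\cdot\xi)^2\big)^{1/2}.
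$$

Truncate the series, and cut it off away from the surface. The error solves an elliptic problem whose source decays like an arbitrarily large power of $|\xi|$, in any prescribed Sobolev norm. By elliptic regularity it contributes an operator of arbitrarily negative order, which depends continuously on $\mathsf Q$.

Finally, $\mathcal H_\sharp-\mathcal H$ is built from the operators $P_\lambda$ and $U-1$, which have finite rank and smooth kernels. This proves Lemma 2.4(iii). ∎
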